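\documentclass[11pt,a4paper]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{qu}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cone}{cone}

\title{Generating Positive Circuits in Quasi-Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The zero sets of the linear dependencies among the columns of a real matrix are the true sets of a matroid Horn function. Allowing only nonnegative dependencies gives another Horn function, whose characteristic models are the complements of the \emph{positive circuits} of the matrix. Generating these circuits is equivalent to enumerating the vertices of a polytope, and to the convex hull problem.

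Suppose that the matrix has at most $N$ columns and at most $N$ positive circuits, and that the nonzero coefficients of each positive circuit differ by a factor of at most $N$. We generate all positive circuits deterministically in time $2^{(\log N)^{O(1)}}$ times a polynomial in the input size. In particular, the vertex and facet descriptions of a polytope can be computed from each other in time quasi-polynomial in their combined length, whenever both consist of integers of at most quasi-polynomial magnitude. The dimension and the degeneracy are arbitrary. The bound $N$ is needed only for stopping: the algorithm finds every circuit, but it does not certify that its list is complete.
\end{abstract}

%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%

B\'erczi, Boros and Makino~\cite{BBM} associated a definite Horn function with every matroid. They showed that its prime implicates come from the circuits and that its characteristic models are the hyperplanes. Both families can be generated in incremental polynomial time~\cite{Sey,KBEGM}, so the canonical representations of a matroid Horn function are easy to find whenever they are short. General Horn functions behave differently. Babin~\cite{Bab} recently proved that their characteristic models cannot be generated from a CNF in output-polynomial time unless $\mathrm{P}=\mathrm{NP}$.

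This paper concerns a class lying between the two. For a real matrix $A$, the zero sets of the solutions of $Ax=0$ are the true sets of a matroid Horn function. The zero sets of the \emph{nonnegative} solutions are also the true sets of a Horn function, and its characteristic models are the complements of the positive circuits of $A$. Circuit elimination, on which the matroid algorithms rely, does not preserve nonnegativity. In fact, generating positive circuits is the same problem as enumerating the vertices of a polytope given by inequalities, or the facets of a polytope given by points.

The complexity of this problem, measured in the input and output size, is a central question of polyhedral computation~\cite[Problems 1--3]{KP}. Output-polynomial algorithms are known in fixed dimension~\cite{Cha}, for simple and simplicial polytopes~\cite{AF,BFM}, for network polyhedra~\cite{Pro}, and for the vertices of $0/1$-polytopes~\cite{BL}. The classical general methods are not output-polynomial on degenerate inputs~\cite{ABS}. For unbounded polyhedra, generating the vertices alone is NP-hard~\cite{KBBEG}. By contrast, the analogous problem for hypergraphs, the generation of minimal transversals, has a quasi-polynomial algorithm due to Fredman and Khachiyan~\cite{FK}.

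We prove a quasi-polynomial bound for polytopes. Let $A$ have $m$ columns and $n$ positive circuits, and let $\kappa$ bound the ratio of two nonzero coefficients in a positive circuit. Our algorithm has output every positive circuit after
\[
2^{(\log (m+n+\kappa))^{O(1)}}
\]
steps, up to a factor polynomial in the input size. For a polytope, $\kappa$ can be taken to be the ratio of the largest to the smallest nonzero slack. Thus the bound is quasi-polynomial for all lattice polytopes whose vertices and facet inequalities have polynomially bounded entries. The result has two limitations. The algorithm needs an upper bound on $n$ and $\kappa$ in order to know when to stop, and the bound is of no use when $\kappa$ is exponentially large. The general vertex enumeration problem is therefore not settled here.

The algorithm looks for a missing circuit by deleting elements and by contracting circuits that are already known. If some missing circuit is small, then deleting a sparse random set of elements is likely to preserve it. Our main structural theorem covers the opposite case: if all missing circuits are much larger than the known ones, then contracting a sparse random family of known circuits is likely to leave some circuit missing. The separate treatment of frequent elements follows~\cite{FK}. The last step of the proof plays a random point against a random inequality, with a union bound over facets and another over vertices. This idea goes back to Figiel, Lindenstrauss and Milman~\cite{FLM}.
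\medskip

Section~\ref{sec:prelim} collects definitions and elementary facts. Section~\ref{sec:algo} states the results and derives the algorithm from the structural theorem, which is proved in Section~\ref{sec:contraction}. Section~\ref{sec:concl} lists the questions that remain open.

%%%%%%%%%%%%%%%%
\section{Preliminaries}\label{sec:prelim}
%%%%%%%%%%%%%%%%

\paragraph{Basic notation.}
We write $x(e)$ for the entry of $x\in\R^E$ at $e\in E$, and $\supp x$ for the support of $x$. Inequalities and maxima of vectors are entrywise. Families of vectors may contain repetitions. The sum of a family $X$ is $\Sigma X$, and the union of its supports is $\supp X$. We put $[k]=\{1,\dots,k\}$ and $a_+=\max\{a,0\}$.

In all proofs $N=2^\ell$, where the integer $\ell$ exceeds a sufficiently large absolute constant, and
\[
\eps=\ell^{-140}.
\]
We make no attempt to optimize exponents.

\paragraph{Positive circuits and Horn functions.}
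A \emph{cone on $E$} is a set $P=L\cap\R^E_+$, where $L$ is a linear subspace of $\R^E$. We use the following standard facts, see e.g.~\cite{Sch}. The cone $P$ is generated by its extreme rays. A nonzero $w\in P$ spans an extreme ray if and only if every vector of $P$ supported within $\supp w$ is a multiple of $w$. If $x,x'\in P$ and $x'\leq x$, then $x-x'\in P$. Finally, by Farkas' lemma, a linear functional that is nonnegative on $P$ agrees on $L$ with a nonnegative combination of the coordinates.

For a matrix $A$ with columns indexed by $E$, let $P_A=\{x\geq 0\mid Ax=0\}$. The supports of the extreme rays of $P_A$ are the \emph{positive circuits} of $A$. The sets $E\setminus\supp x$ for $x\in P_A$ include $E$ and are closed under intersection, so they are the true sets of a definite Horn function. Each of them is an intersection of complements of positive circuits. Hence these complements are the characteristic models, just as the hyperplanes are in the matroid case~\cite{BBM}.

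We call $A$ \emph{$\kappa$-balanced} if its columns can be multiplied by positive numbers so that, on each extreme ray of $P_A$, the ratio of any two nonzero entries is at most $\kappa$. This is the circuit imbalance measure of~\cite{DHNV}, restricted to positive circuits.

\paragraph{Pairs and minors.}
A \emph{pair} $(P,V)$ consists of a cone $P$ on $E$ and a finite family $V$ of nonzero vectors of $P$, called \emph{known}. We always write $Q=\cone V$. The pair is \emph{complete} if $Q=P$. It is \emph{$N$-bounded} if $|E|\leq N$ and $V$ extends to a family of at most $N$ generators of $P$, all of whose nonzero entries lie in $[1,N]$. Those generators that span extreme rays of $P$ and lie outside $Q$ are called \emph{missing}, and their family is denoted by $W$. Thus $P=\cone(V\cup W)$, and
\begin{equation}\label{eq:outside}
\supp v\not\subseteq\supp w\qquad\text{for all } v\in V,\ w\in W.
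\end{equation}

Let $S\subseteq V$ and $T\subseteq E\setminus\supp S$. The \emph{minor} obtained by \emph{contracting} $S$ and \emph{deleting} $T$ is defined as follows. Keep the vectors of $P$ and of $V$ that vanish on $T$, restrict them to $E\setminus(T\cup\supp S)$, and discard the known vectors that have become zero. The result is again a pair, since negative entries on $\supp S$ can be repaired by adding a multiple of $\Sigma S$. Minors of $N$-bounded pairs are $N$-bounded, and minors of complete pairs are complete. In particular, a complete minor stays complete when $S$ and $T$ are enlarged. A contraction or deletion is \emph{fatal} if it results in a complete pair.

\begin{lemma}\label{lem:basic}
Let $(P,V)$ be an $N$-bounded pair and let $w\in W$.
\begin{enumerate}[label={\rm(\alph*)}]\itemsep0em
\item If contracting $X\subseteq V$ is fatal and $\supp X$ contains the support of no missing vector, then $w+N^3\Sigma X\in Q$.
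\item If $x\in P$ and $w+x\in Q$, then some entry of $x$ is at least $N^{-2}$.
\item If $x\in Q$ and $t$ is the smallest nonnegative number with $w+tx\in Q$, then some linear functional $h$ is nonnegative on $Q$ and satisfies $h(w)=-1$ and $h(tx)=1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Outside $\supp X$, the vector $w$ agrees with a nonnegative combination $\sum\lambda_vv$ of known vectors that are nonzero there. Then $\lambda_v\leq N$, so all entries of this combination are at most $N^3$. The vector $w+N^3\Sigma X-\sum\lambda_vv$ therefore lies in $P$ and is supported within $\supp X$. No missing vector can occur in its decomposition, so it lies in $Q$.

(b) Write $w+x=\sum\lambda_vv$ with $\lambda\geq0$. If all entries of $x$ are below $N^{-2}$, then $\lambda_v<N^{-2}$ for all $v$ by~\eqref{eq:outside}. All entries of $w+x$ are then below $1$, a contradiction.

(c) Describe $Q$ by finitely many homogeneous inequalities. One of them is tight at $w+tx$ and violated for slightly smaller $t$. A positive multiple of it is the required functional.
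\end{proof}

\paragraph{Random samples.}
Let $U$ be a set of at most $N$ elements, and let $p\in[N^{-2},1]$ be a power of two. Embed $U$ in the field with $N^2$ elements, and choose a uniformly random polynomial of degree less than $2\ell$ over this field. The elements of $U$ that it maps into a fixed set of size $pN^2$ form a \emph{$p$-sample} of $U$. Each element is chosen with probability $p$, any $2\ell$ of these events are independent, and there are $2^{4\ell^2}$ possible polynomials, called \emph{seeds}~\cite{ABI}.

Besides the usual Chernoff bounds, we use the following inequality~\cite{Mau}. If $Y_1,\dots,Y_n$ are independent nonnegative random variables with sum $Y$, then for $t>0$,
\begin{equation}\label{eq:tail}
\Pr[Y\leq\Ex Y-t]\leq\exp\Bigl(-\frac{t^2}{2\sum_i\Ex Y_i^2}\Bigr).
\end{equation}

%%%%%%%%%%%%%%%%
\section{Generating Positive Circuits}\label{sec:algo}
%%%%%%%%%%%%%%%%

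Our first main result is algorithmic. The encoding length of $A$ is denoted by $\langle A\rangle$.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that, given a rational matrix $A$ with at most $N$ columns and the integer $N$, outputs distinct positive circuits of $A$ and stops in time $2^{(\log N)^{O(1)}}\langle A\rangle^{O(1)}$. If $A$ is $N$-balanced and has at most $N$ positive circuits, then all of them are output.
\end{theorem}

We say that a system of inequalities has \emph{slack ratio at most $\kappa$} on a set of points satisfying it if the inequalities can be scaled so that all their nonzero slacks at these points lie in $[1,\kappa]$.

\begin{corollary}\label{cor:polytopes}
In each of the following problems, a deterministic algorithm outputs all $n$ solutions within $2^{(\log(m+n+\kappa))^{O(1)}}$ steps, up to a factor polynomial in the input size.
\begin{enumerate}[label={\rm(\alph*)}]\itemsep0em
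\item Given $m$ rational inequalities that define a polytope and have slack ratio at most $\kappa$ on its vertices, list the vertices.
\item Given $m$ rational points on which the facet inequalities of their convex hull have slack ratio at most $\kappa$, list the facets.
\end{enumerate}
The algorithm need not know $n$ or $\kappa$, but it then keeps running after the last output. Given a bound $N\geq m+n+\kappa$, it stops within the time bound of Theorem~\ref{thm:main}.
\end{corollary}

For integral points and integral inequalities, $\kappa$ is at most the largest slack. This gives the statement on lattice polytopes made in the introduction.

Our second main result is the structural theorem behind the algorithm.

\begin{theorem}\label{thm:contraction}
Let $(P,V)$ be an incomplete $N$-bounded pair. Suppose that $F\subseteq E$ and $\Delta\geq1$ satisfy
\[
|F\cap\supp v|\leq\Delta\quad(v\in V),\qquad |F\cap\supp w|\geq\Delta/\eps\quad(w\in W).
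\]
Let $X$ be a $p$-sample of a subfamily $V^\circ\subseteq V$, where each $e\in E$ lies in the support of at most $\eps/p$ members of $V^\circ$. Then contracting $X$ is fatal with probability at most $1/2$.
\end{theorem}

The proof is given in Section~\ref{sec:contraction}. To derive Theorem~\ref{thm:main} from it, we need a measure of progress.

Consider a bipartite graph with at least one edge and at most $N$ nodes on each side. We call the nodes on one side \emph{movers} and those on the other side \emph{targets}. The \emph{level} $d$ of the graph is the largest power of two not exceeding the maximum degree of a target. A target is \emph{busy} if its degree is at least $d$. A set of movers is \emph{productive} if it is adjacent to at least an $\eps^2$ fraction of the busy targets. A mover is \emph{frequent} if it is productive by itself. The \emph{rate} of the graph is the power of two $p$ with $\eps/(32d)<p\leq\eps/(16d)$. A graph without edges has no frequent movers.

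\begin{lemma}\label{lem:progress}
If no mover is frequent and $p$ is the rate, then a $p$-sample of the movers is productive with probability at least $3/4$.
\end{lemma}
\begin{proof}
Let $B$ be the set of busy targets, $Y$ the number of edges between $B$ and the sample, and $Y'$ the number of pairs of these edges that share a target. We have $\Ex Y\geq pd|B|\geq\eps|B|/32$. Pairwise independence gives $\operatorname{Var}Y\leq\eps^2|B|\,\Ex Y$ and $\Ex Y'\leq pd\,\Ex Y$. By the inequalities of Chebyshev and Markov, both $Y\geq\Ex Y/2$ and $Y'\leq\Ex Y/4$ hold with probability $1-O(\eps)$. In that case the sample is adjacent to at least $Y-Y'\geq\eps|B|/128\geq\eps^2|B|$ busy targets.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:main}}]
Increase $N$ to a sufficiently large power of two. We describe a search that receives a list $V$ of fewer than $N$ positive circuits and either returns a new one or fails. The algorithm starts with the empty list and repeats the search until it fails or $N$ circuits have been found.

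\paragraph{The search.}
We explore a tree whose nodes are quadruples $(S,T,V^\circ,F^\circ)$. Here $(S,T)$ specifies a minor, whose known vectors and elements we call \emph{alive}. The \emph{pools} $V^\circ$ and $F^\circ$ consist of alive vectors and alive elements, respectively. The root is $(\emptyset,\emptyset,V,E)$.

Each node has two bipartite graphs, in which $v$ and $e$ are adjacent if $e\in\supp v$. In $G_1$, the movers are the members of $V^\circ$ and the targets are all alive elements. In $G_2$, the movers are the members of $F^\circ$ and the targets are all alive vectors. To \emph{play} a set of movers means to add it to $S$ or to $T$, respectively, and to remove from the pools whatever is no longer alive. This removes all targets adjacent to the set.

If no vector is alive, then the node is a leaf. We maximize $\sum_{e\notin\supp S}x(e)$ over the vectors $x\in P_A$ that vanish on $T$ and have entry sum $1$. If the optimum is positive, we return the support of an optimal vertex. This is a new positive circuit, because every known circuit avoiding $T$ lies within $\supp S$. At any other node we proceed as follows.
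\begin{enumerate}[label={\rm(\arabic*)}]\itemsep0em
\item While $G_1$ or $G_2$ has a frequent mover, create a child by playing that mover, and then remove the mover from its pool at the present node.
\item For each graph $G_i$ that still has an edge, and for each seed, create a child by playing the corresponding sample of the movers of $G_i$, taken at the rate of $G_i$.
\end{enumerate}
The tree is explored to depth $5\ell^2/\eps^2$. Every node has $2^{O(\ell^2)}$ children, so there are $2^{O(\ell^{284})}$ nodes. This proves the time bound.

\paragraph{Correctness.}
Suppose that $A$ satisfies the assumptions and that the list is incomplete. The tree depends only on supports, so we may scale the columns and the extreme rays to make $(P_A,V)$ an $N$-bounded pair.

Call a node \emph{good} if its minor is incomplete, contracting any alive vector outside $V^\circ$ is fatal, and deleting any alive element outside $F^\circ$ is fatal. The root is good. A good leaf returns a circuit, since the cone of its minor is nonzero. We claim that every other good node has a good child obtained by a productive move. Let $(P,V)$ now denote the minor at this node.

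If some mover met in step (1) is not fatal, then the first such mover gives the required child. Otherwise step (1) removes only fatal movers from the pools, and the node stays good. It then suffices to find a productive sample in step (2) that is not fatal.

By~\eqref{eq:outside}, an alive vector has a positive entry at an element where some missing vector vanishes. Deleting this element is not fatal, so it belongs to $F^\circ$. Hence $G_2$ has an edge. Let $\Delta\geq1$ be the maximum degree of its targets.

Suppose first that $|F^\circ\cap\supp w|<\Delta/\eps$ for some missing $w$. The sample of $G_2$ avoids $\supp w$ with probability at least $7/8$, and then deleting it is not fatal. By Lemma~\ref{lem:progress}, some such sample is productive.

Suppose now that $|F^\circ\cap\supp w|\geq\Delta/\eps$ for all missing $w$. In particular, the support of a known vector contains the support of no missing vector. Fix $w\in W$. There is a $v\in V$ with $w+tv\notin Q$ for all $t\geq0$. Indeed, if some $v_0\in V$ does not have this property, apply Lemma~\ref{lem:basic}(c) to $x=v_0$. Any $v$ occurring in a decomposition of $w+tv_0$ then has $h(v)=0$, while $h(w)<0$. By Lemma~\ref{lem:basic}(a), contracting $v$ is not fatal. Thus $v\in V^\circ$, and $G_1$ has an edge. Theorem~\ref{thm:contraction}, applied with $F=F^\circ$, shows that the sample of $G_1$ is fatal with probability at most $1/2$. Together with Lemma~\ref{lem:progress}, this proves the claim.

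Along a path of the tree, both graphs only lose nodes. Their levels never increase, and while the level of a graph is constant, its set of busy targets only shrinks. Each graph has at most $\ell+1$ levels, and at most $\ell/\eps^2+1$ productive moves can be made at each level. A path therefore contains fewer than $5\ell^2/\eps^2$ productive moves, so the search reaches a good leaf.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{cor:polytopes}}]
For a nonempty polytope $\{x\mid Bx\leq b\}$, let $L$ be the space of all vectors $(t,tb-Bx)$. The extreme rays of its nonnegative part are spanned by the vectors $(1,b-Bx)$, where $x$ is a vertex. For (b), let $L$ be the space of value vectors of affine functions on the given points. Unless the hull is a single point, the extreme rays of its nonnegative part correspond to the facets. In both cases, Gaussian elimination gives a matrix $A$ with kernel $L$, and $A$ is $\kappa$-balanced. If no bound is given, we apply Theorem~\ref{thm:main} with successive powers of two and suppress repeated outputs.
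\end{proof}

%%%%%%%%%%%%%%%%
\section{Random Contractions}\label{sec:contraction}
%%%%%%%%%%%%%%%%

This section proves Theorem~\ref{thm:contraction}. We assume its hypotheses and suppose, for a contradiction, that contracting $X$ is fatal with probability greater than $1/2$.

The plan is as follows. We add many fatal samples to a missing vector and split the sum into small multiples of known vectors, called pieces. A functional $h$ separates the missing vector from $Q$, and no single sample contributes much to it. We then find many valid inequalities for $P$, each obtained from $h$ by adding a few coordinates, and attach a separate set of pieces to each of them. Sparsifying these sets at random yields a point of $P$ and a valid inequality for $P$ that the point violates.

We use the parameters
\[
\eta=\ell^{-2},\quad \tau=\ell^{-7},\quad \delta=\ell^{-41},\quad K=\ell^{43},\quad \xi=\ell^{-130},\quad M=\ell^{132}.
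\]

\subsection{Independent samples}

Let $X_1,\dots,X_M$ be independent copies of $X$. Put $x_c=\Sigma X_c$ and $x_C=\sum_{c\in C}x_c$ for $C\subseteq[M]$. Note that $\Pr[x_c(e)>0]\leq\eps$ for every $e$, and that $M\eps=\ell^{-8}$.

\begin{lemma}\label{lem:samples}
With positive probability, all of the following hold.
\begin{enumerate}[label={\rm(\alph*)}]\itemsep0em
\item The set $C_0$ of indices $c$ for which contracting $X_c$ is fatal has size at least $M/4$.
\item Every element lies in the support of at most $2\ell$ of the vectors $x_c$.
\item Every $w\in W$ has at least $\Delta/(2\eps)$ positive entries in $F_1=F\setminus\supp x_{[M]}$.
\item Let $r_1,\dots,r_{\ell^{97}}$ be positive multiples of known vectors, let $w$ be a positive multiple of a missing vector, and let $b\in[\ell^{97}]$. Define $f(e)$ as the $b$-th largest of the numbers $r_j(e)$. If $C\subseteq[M]$ satisfies
\[
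f\leq\max\bigl(\{w\}\cup\{x_c\mid c\in C\}\bigr),
\]
then so does some subset of $C$ of size at most $\ell^{100}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We show that each statement fails with probability $o(1)$. For (a), this is a Chernoff bound. Statement (b) fails with probability at most $N(M\eps)^{2\ell}$.

For (c), fix $w$. Put $n=|F\cap\supp w|$ and $a_v=|F\cap\supp w\cap\supp v|$, so that $a_v\leq\Delta\leq\eps n$. Let $X^*=\bigcup_cX_c$. Then $\sum_va_v\Pr[v\in X^*]\leq M\eps n$. Following~\cite{SSS}, consider the sum of the products $a_{v_1}\cdots a_{v_{2\ell}}$ over all ordered tuples of distinct members of $X^*$. Its expectation is at most $(M\eps n)^{2\ell}$. If $\sum_{v\in X^*}a_v>n/2$, then it is at least $(n/2-2\ell\eps n)^{2\ell}\geq(n/4)^{2\ell}$. Hence (c) fails with probability at most $N(4M\eps)^{2\ell}$.

For (d), let $E_f=\{e\mid f(e)>w(e)\}$. We say that a seed \emph{covers} $e\in E_f$ if the sum $x$ of its sample satisfies $x(e)\geq f(e)$. The statement depends only on the \emph{pattern} formed by $E_f$ and this covering relation.

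To count the patterns, write $r_j=\lambda_jv_j$ and $w=\lambda_0w^*$ with $v_j\in V$ and $w^*\in W$. Once $b$, $w^*$ and the $v_j$ are fixed, the pattern is determined by comparing each $\lambda_j$ with at most $N2^{4\ell^2}$ fixed numbers and each $\lambda_j/\lambda_0$ with at most $N$ fixed numbers. So there are $2^{O(\ell^{99})}$ patterns, and their collection does not depend on $X_1,\dots,X_M$.

Fix a pattern and an ordering of $E$. Suppose that some inclusionwise minimal set of samples covering $E_f$ has more than $\ell^{100}$ members. Then there is a sequence of $\ell^{100}$ distinct indices in which every sample covers the first element of $E_f$ left uncovered by its predecessors. Since $f>0$ on $E_f$, a fixed sequence has this property with probability at most $\eps^{\ell^{100}}$. Hence (d) fails with probability at most $2^{O(\ell^{99})}(M\eps)^{\ell^{100}}=o(1)$.
\end{proof}

Fix samples with these properties. Property (d) is unaffected if all $x_c$ are multiplied by the same positive number.

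Let $F_0$ be a smallest set of the form $F_1\cap\supp w$ with $w\in W$. From now on, we replace $L$, $P$, $Q$, $V$ and $W$ by their parts that vanish on $F_1\setminus F_0$. This face of $P$ contains every $x_c$. The family $W$ remains nonempty, all its members are positive on $F_0$, and $|F_0|\geq\Delta/(2\eps)$. By Lemmas~\ref{lem:basic}(a) and~\ref{lem:samples}(c),
\begin{equation}\label{eq:resolve}
w+N^3x_c\in Q\qquad\text{for all } w\in W,\ c\in C_0.
\end{equation}

\subsection{A stable decomposition}

Next we select a missing vector $w$, a functional separating it from $Q$, and a family of pieces. The key requirement is (iv) below: every missing vector cut off by the functional can use almost the same pieces. We achieve this by perturbing an extremal problem with an entropy term, in the spirit of smooth variational principles~\cite{BP}.

\begin{lemma}\label{lem:stable}
After multiplying all $x_c$ by a common positive number and rescaling the members of $W$, there are $w\in W$, a set $C\subseteq[M]$, linear functionals $\mu$ and $h$, and a family $R$ of at most $N^2$ positive multiples of known vectors, called \emph{pieces}, such that the following hold for $x=x_C$ and $z=w+x$.
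\begin{enumerate}[label={\rm(\roman*)}]\itemsep0em
\item The functional $\mu$ is a positive combination of the coordinates in $F_0$. It equals $1$ on $W$ and $N^{-2}$ on $R$. Every set containing at least half of $F_0$ contributes at least $1/5$ to $\mu(w)$.
\item We have $h\geq0$ on $V$, $h\geq-1$ on $W$, and $h(w)=-1$.
\item We have $h(x)\leq\ell^{30}$, $h(r)\leq\ell^{30}N^{-2}$ for $r\in R$, and $h(x_c)\leq\ell^{-107}$ for $c\in C$.
\item We have $\Sigma R\leq z$. For every $w'\in W$ with $h(w')<0$, some subfamily $R'\subseteq R$ satisfies $|R'|\geq(1-\tau)N^2$ and $\Sigma R'\leq w'+x$.
\end{enumerate}
\end{lemma}
\begin{proof}
The proof has three steps.

\paragraph{Step 1: a separating functional.}
For $w\in W$, let $\gamma(w)$ be the geometric mean of its entries on $F_0$. Then $1\leq\gamma(w)\leq N$. For nonempty $B\subseteq C_0$, let $t(B)$ be the least $t\geq0$ such that $w/\gamma(w)+tx_B\in Q$ for all $w\in W$. The entries of $x_B$ are at most $MN^2\leq N^3$. Hence~\eqref{eq:resolve} and Lemma~\ref{lem:basic}(b) give
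\begin{equation}\label{eq:range}
N^{-6}\leq t(B)\leq N^3.
\end{equation}
Choose $B$ to maximize $t(B)(1+\xi)^{|B|}$. Comparison with $C_0$ shows that $|B|\geq M/4-9\ell/\xi>1/\xi$. Scale all $x_c$ so that $t(B)=1$. By maximality,
\begin{equation}\label{eq:leaveout}
t(B\setminus D)\leq(1+\xi)^{|D|}\leq3\qquad\text{for all } D\subseteq B \text{ with } |D|\leq1/\xi.
\end{equation}
Let $w_0\in W$ be a vector that forces $t(B)=1$. Lemma~\ref{lem:basic}(c) gives a functional $h_0$ that is nonnegative on $Q$ and satisfies $h_0(x_B)=1$ and $h_0(w_0)=-\gamma(w_0)$. It follows that $h_0(w)\geq-\gamma(w)$ for all $w\in W$. Taking $D=\{c\}$ in~\eqref{eq:leaveout} gives $(1+\xi)(1-h_0(x_c))\geq1$, so $h_0(x_c)\leq\xi$ for $c\in B$.

Define
\[
\mu(y)=\frac{\gamma(w_0)}{|F_0|}\sum_{e\in F_0}\frac{y(e)}{w_0(e)}.
\]
Then $\mu(x_c)=0$ for all $c$. By the AM--GM inequality, $\mu(w)\geq\gamma(w)$ on $W$, with equality at $w_0$. Rescale the members of $W$ so that $\mu=1$ on $W$. Now $h_0(w_0)=-1$ and $h_0(w)\geq-\gamma(w)\geq-1$ on $W$. Moreover, $w+3x_{B\setminus D}\in Q$ for all $w\in W$ and all $D$ as in~\eqref{eq:leaveout}.

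\paragraph{Step 2: the perturbation.}
Put $\sigma=\tau/(16\ell)$ and $\varphi(a)=a-\sigma(a+1/N)\ln(a+1/N)$. In what follows, $v$ ranges over the known vectors with $\mu(v)>0$, and $\hat v=v/\mu(v)$. For $y\in Q$ with $\mu(y)=1$, let
\[
H(y)=\max\Bigl\{\sum_v\varphi(a_v)\Bigm| a\geq0,\ \sum_va_v\hat v\leq y\Bigr\}.
\]
Every feasible $a$ satisfies $\sum a_v\leq1$ and $|\sum\varphi(a_v)-\sum a_v|\leq2\sigma\ell=\tau/8$. Since $y\in Q$, some feasible $a$ has $\sum a_v=1$. Hence $|H(y)-1|\leq\tau/8$, and every optimal $a$ satisfies $\sum a_v\geq1-\tau/4$.

Choose $w\in W$ and $D\subseteq B$ with $|D|\leq1/\xi$ to minimize
\[
4h_0(w)+H(w+3x_{B\setminus D})+\xi|D|.
\]
Comparison with $(w_0,\emptyset)$ gives $4h_0(w)+\xi|D|\leq-4+\tau/4$. Therefore $\gamma(w)\geq-h_0(w)\geq1-\tau$ and $|D|+1\leq1/\xi$. Put $C=B\setminus D$, multiply all $x_c$ by $3$, and let $x=x_C$ and $z=w+x$. We now have $h_0(x)\leq3$ and $h_0(x_c)\leq3\xi$ for $c\in C$.

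The numbers $\alpha_e=\gamma(w_0)w(e)/w_0(e)$ for $e\in F_0$ have arithmetic mean $1$ and geometric mean at least $1-\tau$. So the mean of $(\sqrt{\alpha_e}-1)^2$ is at most $2\tau$, and at most a tenth of the $\alpha_e$ are below $1/2$. This proves the last assertion of (i).

Let $a$ be optimal for $H(z)$. The Karush--Kuhn--Tucker conditions give a nonnegative combination $\psi$ of the coordinates such that $\varphi'(a_v)\leq\psi(\hat v)$ for all $v$, and $\psi(z)=\sum a_v\varphi'(a_v)\leq2$. Let $a'$ be optimal for $H(y)$. Since $\varphi''(a)=-\sigma/(a+1/N)$, we have
\[
\varphi(a'_v)\leq\varphi(a_v)+\varphi'(a_v)(a'_v-a_v)-\frac{\sigma\,(a_v-a'_v)_+^2}{2(a_v+1/N)}.
\]
We sum over $v$ and apply the Cauchy--Schwarz inequality, using $\sum(a_v+1/N)\leq2$. This gives
\begin{equation}\label{eq:concave}
H(y)\leq H(z)+\psi(y-z)-\frac\sigma4\Bigl(\sum_v(a_v-a'_v)_+\Bigr)^2.
\end{equation}
For $y=z-x_c$ with $c\in C$, the choice of $D$ gives $H(y)\geq H(z)-\xi$. Hence $\psi(x_c)\leq\xi$. For $y=w'+x$ with $w'\in W$, the choice of $w$ and~\eqref{eq:concave} give
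\begin{equation}\label{eq:margin}
(4h_0+\psi)(w')\geq(4h_0+\psi)(w)+\frac\sigma4\Bigl(\sum_v(a_v-a'_v)_+\Bigr)^2.
\end{equation}
Let $\beta=-(4h_0+\psi)(w)$, which is at least $1$, and let $\omega=\sigma\tau^2/64=\ell^{-22}/1024$. Define
\[
h=\bigl(4h_0+\psi+(\beta-\omega)\mu\bigr)/\omega.
\]
Then (ii) holds, $h(x)\leq14/\omega\leq\ell^{30}$, and $h(x_c)\leq13\xi/\omega\leq\ell^{-107}$ for $c\in C$. Furthermore, if $h(w')<0$, then~\eqref{eq:margin} yields $\sum_v(a_v-a'_v)_+\leq2\sqrt{\omega/\sigma}=\tau/4$.

\paragraph{Step 3: the pieces.}
For every $v$, take $\lfloor N^2a_v\rfloor$ copies of $\hat v/N^2$. There are at most $N^2$ copies, and their sum is at most $z$. The functional $h+\mu$ is nonnegative on $V\cup W$, and hence on $P$. So the $h$-values of the copies add up to at most $(h+\mu)(z)=h(x)=O(\ell^{22})$. At most $\tau N^2/4$ copies therefore have $h$-value above $\ell^{30}N^{-2}$. Let $R$ consist of the other copies. This completes (i) and (iii).

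If $h(w')<0$, take $\lfloor N^2\min\{a_v,a'_v\}\rfloor$ of the copies of each $\hat v/N^2$, and let $R'$ consist of those belonging to $R$. Then $\Sigma R'\leq w'+x$ and $|R'|\geq(1-3\tau/4)N^2-N\geq(1-\tau)N^2$, which proves (iv).
\end{proof}

\subsection{Valid inequalities}

We keep the notation of Lemma~\ref{lem:stable}. Put $s=z-\Sigma R\in P$. By (iv) with $w'=w$, we have $\mu(s)\leq\tau$. Also $h(s)\leq h(z)\leq\ell^{30}$.

The next lemma finds a threshold $g$ and a vector $q$ that dominates the sum of any $g/2$ pieces, while sums of $g$ pieces exceed $q$ in many coordinates. Averages of a few such coordinates turn $h$ into valid inequalities for $P$.

\begin{lemma}\label{lem:ineq}
There are an integer $g\in[N^2]$, a vector $q\in P$, pairwise disjoint subfamilies $R_1,\dots,R_K\subseteq R$ of size at most $\ell^7g$, and nonnegative combinations $\mu_1,\dots,\mu_K$ of the coordinates, such that the following hold for all $i\in[K]$.
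\begin{enumerate}[label={\rm(\roman*)}]\itemsep0em
\item Any sum of at most $g/2$ pieces is at most $q$, and $h(q)\leq\ell^{37}$.
\item We have $\mu_i(z)=1$, $\mu_i(q)\leq1$, $\mu_i(x)\leq\ell^{-5}$, and $\mu_i(\Sigma R_i)\geq\mu_i(q)+7\eta/8$.
\item The functional $\nu_i=(1-5\ell^{-5})h+\mu_i$ is nonnegative on $P$, and $\nu_i(w)\leq5\ell^{-5}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\theta_j(e)$ be the sum of the $2^j$ largest numbers $r(e)$ with $r\in R$, and put $\theta_{-1}=0$. Note that $\theta_j\leq z$. Let $J\leq2\ell$ be the least integer with $2^J\geq4\eps N^2$. Starting from $q_0=0$, we try to construct vectors $q_0,\dots,q_{J+1}\in P$ with
\begin{equation}\label{eq:invariant}
\theta_{j-1}\leq q_j,\qquad \mu(q_j)\leq2\eta j,\qquad h(q_j)\leq3\eta j\ell^{37}.
\end{equation}
Given $q_j$, put $q'=q_j+\eta(z+x/\tau)$ and $E_j=\{e\mid\theta_j(e)>q'(e)\}$. Consider the linear program
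\begin{equation}\label{eq:lp}
\min\Bigl\{\tau\lambda_s+N^{-2}\sum_{r\in R}\lambda_r\Bigm|\lambda\geq0,\ \ y=\lambda_ss+\sum_{r\in R}\lambda_rr,\ \ y(e)\geq z(e)\ \text{for } e\in E_j\Bigr\}.
\end{equation}
It is feasible, as we may set all variables $\lambda$ to $1$. If its value is at most $\eta$, then an optimal $y$ has $\mu(y)\leq\eta$ and $h(y)\leq\eta\ell^{37}$. In this case $q_{j+1}=q'+y$ satisfies~\eqref{eq:invariant}.

The construction cannot reach $q_{J+1}$. Indeed, every piece has at most $\Delta$ positive entries in $F_0$, and $|F_0|\geq\Delta/(2\eps)$. So at least half of the elements of $F_0$ lie in the support of at most $4\eps N^2$ pieces. On these elements $\theta_J=w-s$. Lemma~\ref{lem:stable}(i) would then give $\mu(q_{J+1})\geq1/5-\tau$, contradicting~\eqref{eq:invariant}.

Hence the value of~\eqref{eq:lp} exceeds $\eta$ for some $j\leq J$. Put $g=2^j\leq8\eps N^2$ and $q=q_j$, so that (i) holds. By duality, there are numbers $b_e\geq0$ for $e\in E_j$ with
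\[
\sum b_ez(e)>\eta,\qquad \sum b_es(e)\leq\tau,\qquad \sum b_er(e)\leq N^{-2}\quad(r\in R).
\]
Choose $e\in E_j$ at random with probability proportional to $b_ez(e)$. Then
\begin{equation}\label{eq:spread}
\Ex\,\frac{s(e)}{z(e)}\leq\frac\tau\eta=\ell^{-5},\qquad \Ex\,\frac{r(e)}{z(e)}\leq\frac1{\eta N^2}\quad(r\in R).
\end{equation}
Make $K\ell^7$ independent draws and divide them into $K$ groups of size $\ell^7$. Let $\mu_i(y)$ be the average of $y(e)/z(e)$ over the $i$-th group. Every $e\in E_j$ satisfies
\begin{equation}\label{eq:violator}
z(e)\geq\theta_j(e)>q(e)+\eta z(e)+\ell^5x(e),
\end{equation}
which gives the first three statements of (ii).

Assign to each draw $e$ a set of $g$ pieces attaining $\theta_j(e)$, by a fixed rule. Then remove every piece that was assigned to more than one draw. Condition on all draws but one. The other draws have at most $K\ell^7g$ pieces, so by~\eqref{eq:spread} the expected sum of $r(e)/z(e)$ over the pieces removed from the remaining draw is at most $8K\ell^7\eps/\eta$. By Markov's inequality and a union bound, this loss is at most $\eta/8$ for all draws, except with probability $64K^2\ell^{14}\eps/\eta^2=o(1)$. Let $R_i$ consist of the pieces left to the draws of group $i$. These families are disjoint, and~\eqref{eq:violator} gives the last statement of (ii).

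For (iii), let $w'\in W$ satisfy $h(w')<0$, and take $R'$ from Lemma~\ref{lem:stable}(iv). The vector $s'=z-\Sigma R'$ is the sum of $s$ and at most $\tau N^2$ pieces. Thus $s'(e)/z(e)$ lies in $[0,1]$ and has expectation at most $2\ell^{-5}$. By a Chernoff bound, $\mu_i(s')\leq4\ell^{-5}$ except with probability $e^{-\Omega(\ell^2)}$. As $|W|\leq N$, we can fix the draws so that (ii) holds and this estimate holds for all $i$ and all such $w'$.

From $w'\geq z-s'-x$ we now get $\mu_i(w')\geq1-5\ell^{-5}$. Since $h(w')\geq-1$, this gives $\nu_i(w')\geq0$. On all other members of $V\cup W$, both $h$ and $\mu_i$ are nonnegative. Finally, $h(w)=-1$ and $\mu_i(w)\leq1$ give $\nu_i(w)\leq5\ell^{-5}$.
\end{proof}

By Farkas' lemma, there are coefficients $\nu_{i,e}\geq0$ such that $\nu_i(y)=\sum_e\nu_{i,e}\,y(e)$ for all $y\in L$. Put
\[
\rho=\min\{1,\ell^6/g\},\qquad k=\lfloor\delta^2/\rho\rfloor.
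\]
Let $R_{i,e}$ consist of $k$ pieces of $R_i$ with the largest entries at $e$, or of all of $R_i$ if $|R_i|<k$. We show that these few entries account for almost all of $\nu_i(\Sigma R_i)$. This is where Lemma~\ref{lem:samples}(d) is used.

\begin{lemma}\label{lem:light}
For every $i\in[K]$,
\[
\sum_{e\in E}\nu_{i,e}\sum_{r\in R_{i,e}}r(e)\geq\mu_i(q)+\frac{3\eta}4.
\]
\end{lemma}
\begin{proof}
Let $f_j(e)$ be the $j$-th largest of the numbers $r(e)$ with $r\in R_i$. We claim that
\begin{equation}\label{eq:quantile}
j\sum_e\nu_{i,e}f_j(e)=O(\ell^{-4})\qquad\text{whenever } k<j\leq|R_i|.
\end{equation}
For such $j$ we have $j/|R_i|\geq\delta^2/(\rho\ell^7g)\geq\ell^{-95}$. Draw $\ell^{97}$ pieces from $R_i$ uniformly and independently. Put $\vartheta=\ell^{97}j/|R_i|\geq\ell^2$, and let $f(e)$ be the $\lceil\vartheta/2\rceil$-th largest entry at $e$ among the drawn pieces.

For each $e$, at least $j$ pieces of $R_i$ have $r(e)\geq f_j(e)$. At most $j/8$ of them have $r(e)>8z(e)/j$, because $\Sigma R_i\leq z$. By Chernoff bounds and a union bound over $E$, some outcome satisfies $f_j\leq f\leq8z/j$. Lemma~\ref{lem:samples}(b) then gives
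\[
jf\leq8(w+x)\leq\max\bigl(\{16w\}\cup\{32\ell x_c\mid c\in C\}\bigr).
\]
We divide by $32\ell$ and apply Lemma~\ref{lem:samples}(d). This yields a set $C'\subseteq C$ of size at most $\ell^{100}$ with
\[
jf_j\leq jf\leq16w+32\ell x_{C'}.
\]
Here $\nu_i(w)\leq5\ell^{-5}$ and $\nu_i(x_{C'})\leq h(x_{C'})+\mu_i(x)\leq\ell^{-7}+\ell^{-5}$. This proves~\eqref{eq:quantile}.

The ranks $k+1,\dots,|R_i|$ are covered by at most $2\ell+1$ intervals of the form $[j,2j)$ with $k<j\leq|R_i|$. By~\eqref{eq:quantile}, the left-hand side in the lemma is at least $\nu_i(\Sigma R_i)-O(\ell^{-3})\geq\nu_i(\Sigma R_i)-\eta/8$. As $h$ is nonnegative on pieces, $\nu_i(\Sigma R_i)\geq\mu_i(\Sigma R_i)\geq\mu_i(q)+7\eta/8$.
\end{proof}

\subsection{Sparsification}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:contraction}}]
Lemma~\ref{lem:light} forces $k\geq1$. Hence $\rho=\ell^6/g<1$ and $Kk\leq K\delta^2g/\ell^6\leq g/4$. Let $R^*=R_1\cup\dots\cup R_K$. Keep each piece $r\in R^*$ independently with probability $\rho$, and let $\chi_r\in\{0,1\}$ indicate this event. Define a random vector of $L$ by
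\[
u=q+\frac\eta4z+\sum_{r\in R^*}\Bigl(\frac{\chi_r}\rho-1\Bigr)r.
\]
Let $Z_i$ be the set of elements $e$ for which some piece of $R_{i,e}$ is kept, and define the random functional $d_i(y)=\sum_{e\in Z_i}\nu_{i,e}\,y(e)$.

\paragraph{The point $u$ lies in $P$.}
Fix $e\in E$. Let $D_e$ consist of $\lfloor g/4\rfloor$ pieces of $R^*$ with the largest entries at $e$ (all of $R^*$ if there are fewer), together with $R_{1,e},\dots,R_{K,e}$. Then $|D_e|\leq g/2$, so $\sum_{r\in D_e}r(e)\leq q(e)$ by Lemma~\ref{lem:ineq}(i). Every $r\in R^*\setminus D_e$ has $r(e)\leq4z(e)/g$, and therefore
\[
\sum_{r\in R^*\setminus D_e}\Ex\bigl(\chi_rr(e)/\rho\bigr)^2\leq\frac{4z(e)^2}{g\rho}=\frac{4z(e)^2}{\ell^6}.
\]
By~\eqref{eq:tail}, these pieces contribute less than $-\eta z(e)/4$ to $u(e)$ with probability at most $e^{-\ell^2/128}$. If $z(e)=0$, they contribute nothing. Thus, except with probability $e^{-\Omega(\ell^2)}$,
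\begin{equation}\label{eq:point}
u(e)\geq\sum_{r\in D_e}\frac{\chi_r}\rho\,r(e)\geq0\qquad\text{for all } e\in E.
\end{equation}
In particular, $u\in P$.

\paragraph{A valid inequality.}
Fix $y\in V\cup W$. Since $\Pr[e\in Z_i]\leq k\rho\leq\delta^2$, we have $\Ex\,d_i(y)\leq\delta^2\nu_i(y)$. So the event $d_i(y)>\delta\nu_i(y)$ has probability at most $\delta$. These $K$ events are independent, because the families $R_i$ are disjoint. At most $2\delta K$ of them occur, except with probability $e^{-\delta K/3}=e^{-\ell^2/3}$.

If the $i$-th event does not occur, then $d_i(y)-\mu_i(y)\leq\delta\nu_i(y)$. If it does, we use the fact that $\nu_i-\mu_i$ does not depend on $i$:
\[
d_i(y)-\mu_i(y)\leq\nu_i(y)-\mu_i(y)=\frac1K\sum_{j=1}^K\bigl(\nu_j(y)-\mu_j(y)\bigr)\leq\frac1K\sum_{j=1}^K\nu_j(y).
\]
Adding these estimates gives
\begin{equation}\label{eq:valid}
\sum_{i=1}^K\bigl(d_i(y)-\mu_i(y)-3\delta\nu_i(y)\bigr)\leq0.
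\end{equation}
There are at most $N$ generators. Except with probability $e^{-\Omega(\ell^2)}$, inequality~\eqref{eq:valid} holds for all of them, and hence for all $y\in P$.

\paragraph{The contradiction.}
Put
\[
Y_i=\sum_e\nu_{i,e}\sum_{r\in R_{i,e}}\frac{\chi_r}\rho\,r(e),\qquad \Gamma=\frac1K\sum_{i=1}^K\bigl(Y_i-\mu_i(u)-3\delta\nu_i(u)\bigr).
\]
If~\eqref{eq:point} holds, then $Y_i\leq d_i(u)$, since the inner sum in $Y_i$ vanishes for $e\notin Z_i$. If also~\eqref{eq:valid} holds on $P$, then $\Gamma\leq0$.

For every outcome we have $u\geq-z$ and $Y_i\leq\nu_i(z)/\rho$. As $\nu_i(z)\leq\ell^{30}+1$ and $1/\rho\leq N^2$, this gives $\Gamma\leq N^3$. Therefore
\[
\Ex\,\Gamma\leq N^3e^{-\Omega(\ell^2)}<\eta/4.
\]
On the other hand, $\Ex u=q+\eta z/4$. By Lemma~\ref{lem:ineq}, we get $\Ex\,\mu_i(u)=\mu_i(q)+\eta/4$ and $\Ex\,\nu_i(u)\leq\ell^{38}$. By Lemma~\ref{lem:light}, $\Ex Y_i\geq\mu_i(q)+3\eta/4$. Hence
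\[
\Ex\,\Gamma\geq\eta/2-3\delta\ell^{38}=\eta/2-3\ell^{-3}>\eta/4.
\]
This contradiction proves the theorem.
\end{proof}

%%%%%%%%%%%%%%%%
\section{Conclusions}\label{sec:concl}
%%%%%%%%%%%%%%%%

We studied the Horn functions that arise from matroid Horn functions of real matrices when the dependencies are required to be nonnegative. Their characteristic models, and with them the vertices and facets of polytopes, can be found in time quasi-polynomial in the input size, the output size and the imbalance $\kappa$. Two questions separate this from an output-quasi-polynomial algorithm for all polytopes.

Our proof takes union bounds over the missing vectors, in particular in Lemma~\ref{lem:ineq}. So it does not exclude that the search fails on a short list from which a huge number of circuits are missing.

\begin{qu}
Can the completeness of a list of positive circuits be decided in quasi-polynomial time, at least for polynomially bounded $\kappa$, without a bound on the total number of positive circuits?
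\end{qu}

The size of the entries matters only through the range~\eqref{eq:range}, which determines the number of samples needed in Lemma~\ref{lem:stable}.

\begin{qu}
Does Theorem~\ref{thm:main} hold without the assumption that $A$ is $N$-balanced?
\end{qu}

\end{document}
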